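\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{theor}{Theorem}[section]
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{otherth}{Theorem}
\renewcommand{\theotherth}{\Alph{otherth}}

\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\Hl}{\mathcal H_{\boldsymbol\lambda}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Hankel matrices and Besov spaces]
{Hankel matrices acting between weighted Besov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{47B35, 30H25, 32A37, 46E22}
\keywords{Hankel matrix, Hankel form, Carleson measure, Dirichlet space, Besov space, Drury--Arveson space}

\begin{abstract}
Bao, Guo, Sun and Wang described the Hankel matrices that are bounded on the Dirichlet space by a Carleson measure condition. We characterize the bounded and the compact Hankel matrices, with arbitrary complex entries, between any two analytic Besov spaces $B_p^s$ and $B_q^t$ with $1<p,q<\infty$ and $s,t\in\mathbb R$. This follows from a theorem on the unit ball of $\mathbb C^n$, valid for all weights that are roughly constant on Bergman balls: a Hankel form is bounded exactly when two measures built from its symbol are Carleson measures. In particular, the theorem of Arcozzi, Rochberg, Sawyer and Wick on bilinear forms extends to the Drury--Arveson space. The proof uses a truncation lemma for analytic functions in place of capacities.
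\end{abstract}

\maketitle

\section{Introduction}

A complex sequence $\boldsymbol\lambda=\{\lambda_j\}_{j\ge0}$ determines the Hankel matrix $(\lambda_{j+k})_{j,k\ge0}$. Applying this matrix to the coefficients of a polynomial $f(z)=\sum_ka_kz^k$ gives the Hankel type operator
$$
\Hl(f)(z)=\sum_{j=0}^\infty\Big(\sum_k\lambda_{j+k}a_k\Big)z^j .
$$
We call $\Hl$ bounded (or compact) between two spaces of analytic functions on the unit disk $\D$ if it extends from the polynomials to a bounded (or compact) operator.

The spaces we use make sense in every dimension. Let $\B$ be the unit ball of $\mathbb C^n$, with normalized volume $dA$, and let $H(\B)$ be the space of analytic functions on $\B$. Put $\rho(z)=1-|z|^2$ and $R=\sum_jz_j\partial/\partial z_j$. For $1<p<\infty$ and $s\in\mathbb R$, the Besov space $B_p^s$ consists of those $f\in H(\B)$ for which
$$
\|f\|^p_{B_p^s}=\int_\B|(I+R)^mf|^p\rho^{(m-s)p-1}\,dA<\infty,
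$$
where $m>s$ is a nonnegative integer. For $n=1$ this scale contains the Hardy space $H^2=B_2^0$, the Dirichlet space $\mathcal D=B_2^{1/2}$, the weighted Bergman spaces ($s<0$) and the Dirichlet type spaces $\mathcal D^p_\alpha=B_p^{1-(\alpha+1)/p}$. A positive Borel measure $\mu$ on $\B$ is an \emph{$r$-Carleson measure} for a space $X$ if the embedding $X\to L^r(\mu)$ is bounded. We write $\|\mu\|_{X,r}$ for the norm of this embedding, and we call $\mu$ \emph{vanishing} if the embedding is compact.

Z. Nehari \cite{Ne} characterized the Hankel matrices bounded on $H^2$. For the Dirichlet space, G. Bao, K. Guo, F. Sun and Z. Wang proved the following.

\begin{otherth}\cite[Theorems 1.1 and 4.1]{BGSW}\label{A}
Let $h(z)=\sum_j\overline{\lambda_j}z^j$. Then $\Hl$ is bounded (compact) on $\mathcal D$ exactly when $h\in H(\D)$ and $|h'|^2dA$ is a (vanishing) $2$-Carleson measure for $\mathcal D$.
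\end{otherth}

Our first result treats every pair of spaces in the scale. As usual $1/p+1/p'=1$ and $x_+=\max\{x,0\}$.

\begin{theor}\label{disk}
Let $n=1$, $1<p,q<\infty$ and $s,t\in\mathbb R$. Let $h(z)=\sum_j\overline{\lambda_j}z^j$, and fix a positive integer $N>\max\{t,\,-s,\,t-s+(\frac1p-\frac1q)_+\}$. Then $\Hl:B_p^s\to B_q^t$ is bounded if and only if $h\in H(\D)$ and both of the following conditions hold.
\begin{enumerate}
\item[(i)] $|R^Nh|^q\rho^{(N-t)q-1}dA$ is a $q$-Carleson measure for $B_p^s$.
\item[(ii)] $|R^Nh|^{p'}\rho^{(N+s)p'-1}dA$ is a $p'$-Carleson measure for $B_{q'}^{-t}$.
\end{enumerate}
Condition {\rm(i)} implies {\rm(ii)} if $t>0$, or if $p=q'$ and $s+t\ge0$. Condition {\rm(ii)} implies {\rm(i)} if $s<0$, or if $p=q'$ and $s+t\le0$.
\end{theor}

The boundedness part of Theorem \ref{A} is the case $p=q=2$, $s=t=1/2$, $N=1$. In general neither condition can be dropped; see Section 6.

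By duality, Theorem \ref{disk} is a statement about Hankel forms. For $h\in H(\B)$ and polynomials $f,g$, let
$$
\Gamma_h(f,g)=\langle fg,h\rangle,\qquad
\langle\varphi,h\rangle=\lim_{x\to1^-}\int_{\partial\B}\varphi(\zeta)\overline{h(x\zeta)}\,d\sigma(\zeta),
$$
where $\sigma$ is normalized surface measure. On the disk, the boundedness of $\Gamma_h$ on $B_p^s\times B_{p'}^{-s}$, $0<s<1$, was studied by R. Rochberg and Z. Wu \cite{RW,Wu} for $p=2$ and by D. Blasi and J. Pau \cite{BP} for general $p$. C. Cascante and J. F\`abrega \cite{CF} extended these results to B\'ekoll\'e weights. They work with conjugate exponents and need one negative smoothness index, and they single out two positive indices as the harder case. For that case, Wu \cite{Wu} has results for $p=2$ and unequal indices, and N. Arcozzi, R. Rochberg, E. Sawyer and B. Wick \cite{ARSW} settled $\mathcal D\times\mathcal D$. C. Cascante and J. Ortega gave another proof of the latter theorem \cite{CO1} and treated real variable forms on Sobolev spaces of the circle \cite{CO2}. These results are analogues of the form boundedness criterion of V. Maz'ya and I. Verbitsky \cite{MV}. On the ball, the Hardy space case is due to R. Coifman, R. Rochberg and G. Weiss \cite{CRW}, and pairs of Bergman spaces were treated by J. Pau and R. Zhao \cite{PZ}.

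Our main theorem needs no relation between the two spaces, holds in all dimensions, and allows nonradial weights. A positive Borel function $U$ on $\B$ is \emph{moderate}, with exponent $\kappa\ge0$, if
\begin{equation}\label{mod}
U(z)\le C\,U(w)\Big(\frac{|1-\langle z,w\rangle|^2}{\rho(z)\rho(w)}\Big)^\kappa,\qquad z,w\in\B .
\end{equation}
Such a $\kappa$ exists precisely when $U(z)$ and $U(w)$ are uniformly comparable for points at Bergman distance at most $1$. Let $d\tau=\rho^{-n-1}dA$, and let $L^p_U$ be the space with norm $\|F\|_{p,U}=\|FU\|_{L^p(\tau)}$. Define $B_p(U)\subset H(\B)$ by the norm $\|\rho^m(I+R)^mf\|_{p,U}$, where $m>\kappa+n$ is an integer. By Lemma \ref{LP} the choice of $m$ is immaterial, and $B_p^s=B_p(\rho^{n/p-s})$.

\begin{theor}\label{main}
Let $n\ge1$ and $1<p,q<\infty$. Let $U,V$ be moderate weights with exponent $\kappa$, and put $X=B_p(U)$, $Y=B_q(V)$. Fix an integer $N>2\kappa+2n$. For $h\in H(\B)$ set
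$$
d\mu_1=\Big|\frac{\rho^{n+N}R^Nh}{V}\Big|^{q'}d\tau,\qquad
d\mu_2=\Big|\frac{\rho^{n+N}R^Nh}{U}\Big|^{p'}d\tau .
$$
Then $\Gamma_h$ is bounded on $X\times Y$ if and only if $\mu_1$ is a $q'$-Carleson measure for $X$ and $\mu_2$ is a $p'$-Carleson measure for $Y$. Moreover,
\begin{equation}\label{norm}
\|\Gamma_h\|\approx|h(0)|+\|\mu_1\|_{X,q'}+\|\mu_2\|_{Y,p'} .
\end{equation}
If $U=\rho^{n/p-s}$ and $V=\rho^{n/q-t}$, so that $X=B_p^s$ and $Y=B_q^t$, the same holds for every positive integer
\begin{equation}\label{thr}
N>\max\Big\{-s,\ -t,\ -s-t+n\Big(\frac1p+\frac1q-1\Big)_+\Big\}.
\end{equation}
\end{theor}

The corresponding results on compactness are in Section 5.

The Drury--Arveson space $H_n^2$ has reproducing kernel $(1-\langle z,w\rangle)^{-1}$ and equals $B_2^{(n-1)/2}$ with an equivalent norm. The symbols of its bounded Hankel forms make up the dual of the weak product $H_n^2\odot H_n^2$, and a Carleson measure condition is known to be sufficient for boundedness; see \cite{RSu,RS}. To the best of our knowledge, its necessity has not been proved before for $n\ge2$.

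\begin{cor}\label{DA}
Let $b\in H(\B)$ and let $k>(n-1)/2$ be an integer. Then the following conditions are equivalent.
\begin{enumerate}
\item[(i)] The form $(f,g)\mapsto\langle fg,b\rangle_{H_n^2}$ is bounded on $H_n^2\times H_n^2$.
\item[(ii)] $|R^kb|^2\rho^{2k-n}dA$ is a $2$-Carleson measure for $H_n^2$.
\end{enumerate}
\end{cor}

The substance of Theorem \ref{main} is the necessity. Up to a remainder, $\Gamma_h$ is a sum of two paraproducts in the spirit of J.-M. Bony \cite{Bo}, and one has to show that they cannot cancel. As in \cite{MV,ARSW}, we test the form on one function that is almost constant on a set and another that is concentrated on that set. Those papers obtain the first function from a capacitary extremal. Here it comes from Lemma \ref{trunc}, which is the main new step and does not involve the weights. We also use molecules in the manner of \cite{CR}, a tree like that of \cite{ARS}, and random signs as in D. Luecking's work \cite{Lu}.

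We write $a\lesssim b$ or $a=O(b)$ when $|a|\le Cb$, with $C$ depending only on the dimension, the weights and the fixed parameters, and $a\approx b$ when $a\lesssim b\lesssim a$. Integrals with no indicated domain are over $\B$.

\section{Weighted Besov spaces and their Carleson measures}

This section collects the tools used later. Put
$$
\delta(z,w)=|1-\langle z,w\rangle|,\qquad
e_w(z)=\frac{\rho(w)}{1-\langle z,w\rangle},\qquad
\omega(z,w)=|e_w(z)| .
$$
The function $\delta^{1/2}$ satisfies the triangle inequality on $\overline\B$ \cite[Proposition 5.1.2]{Ru}. Also $\rho(z),\rho(w)\le2\delta(z,w)$. For $0\le x\le1$ we have $\delta(z,w)\le2\delta(xz,w)$ and $\delta(xz,w)\approx1-x+\delta(z,w)$. It follows that
\begin{equation}\label{om}
\omega\le2,\qquad \omega(z,v)\,\omega(v,w)\le8\,\omega(z,w),\qquad \omega(xz,w)\le2\,\omega(z,w).
\end{equation}

\begin{lemma}
Let $J$ be an integer, $k$ a nonnegative integer and $0\le x_0\le1$. Then
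\begin{gather}
|R^ke_w^J(z)|\lesssim\omega(z,w)^J\delta(z,w)^{-k},\label{der}\\
\int\frac{\omega(z,w)^J}{\delta(z,w)^\theta}\,d\tau(w)\lesssim\rho(z)^{-\theta}\qquad(J>n,\ \theta>0),\label{FR}\\
\int_0^{x_0}\rho(xz)^{\theta-1}\frac{\omega(xz,w)^J}{\delta(xz,w)^\theta}\,dx\lesssim\omega(x_0z,w)^J\qquad(J\ge1,\ 0<\theta\le1).\label{ray}
\end{gather}
If $J\ge1$ and $0<\theta\le1/2$, then
\begin{equation}\label{hol}
|e_w(v)^J-e_w(y)^J|\lesssim\Big(\frac{\delta(y,v)}{\delta(y,w)}\Big)^\theta\max\{\omega(v,w),\omega(y,w)\}^J,
\end{equation}
and this maximum is at most $\min\{2,\,8\omega(y,w)/\omega(y,v)\}$.
\end{lemma}

\begin{proof}
Differentiation gives \eqref{der}, and \eqref{FR} is \cite[Proposition 1.4.10]{Ru}. In \eqref{ray} we may take $x_0=1$ after replacing $z$ by $x_0z$. Then use $\rho(xz)\ge1-x$ and $\delta(xz,w)\approx1-x+\delta(z,w)$.

It suffices to prove \eqref{hol} for $J=1$ and $\delta(y,v)\le\delta(y,w)$. The left side is then $\omega(v,w)|\langle v-y,w\rangle|/\delta(y,w)$. Since $|v-y|^2\le2\delta(y,v)$,
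$$
|\langle v-y,w\rangle|\le|v-y||w-y|+|\langle v-y,y\rangle|
\le2\sqrt{\delta(y,v)\delta(y,w)}+3\delta(y,v).
$$
This gives \eqref{hol}. The last assertion follows from \eqref{om}.
\end{proof}

Let $Z$ be moderate with exponent $\kappa$, so that $\rho^\kappa\lesssim Z\lesssim\rho^{-\kappa}$. If $k>\kappa+n$, the operator
\begin{equation}\label{schur}
F\longmapsto\int\Big(\frac{\rho(\cdot)\rho(w)}{\delta(\cdot,w)^2}\Big)^kF(w)\,d\tau(w)
\end{equation}
is bounded on $L^r_Z$ for $1\le r\le\infty$. Indeed, \eqref{mod} reduces this to the case $Z=1$ with $k-\kappa$ in place of $k$. That kernel is symmetric and has bounded integrals by \eqref{FR}, which also holds for real $J>n$. The sub-mean value property gives
\begin{equation}\label{sub}
\|g\|_{r_2,Z}\lesssim\|g\|_{r_1,Z},\qquad g\in H(\B),\quad 1\le r_1\le r_2\le\infty .
\end{equation}
We also use the reproducing formula \cite[Theorem 2.2]{Zhu}: if $J>n$, $g\in H(\B)$ and $\rho^Jg\in L^1(\tau)$, then
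\begin{equation}\label{rep}
g=c_J\int g(w)e_w^J\,d\tau(w).
\end{equation}

Call an integer $N$ \emph{admissible for $(r,Z)$} if, for each integer $k\ge N$ and each $c\ge0$,
\begin{equation}\label{lp}
\|\rho^kg\|_{r,Z}\approx|g(0)|+\|\rho^{k+1}(R+c)g\|_{r,Z},\qquad g\in H(\B).
\end{equation}

\begin{lemma}\label{LP}
Let $1<r\le\infty$. Every integer $N>\kappa+n$ is admissible for $(r,Z)$. If $Z=\rho^{n/r-s}$, every integer $N>s$ is admissible.
\end{lemma}

\begin{proof}
The second assertion is the classical Hardy--Littlewood theorem for Bergman and growth spaces; see \cite{BB,Zhu}. For the first, let $g_1=(R+c)g$. If either side of \eqref{lp} is finite, then by \eqref{sub} both $g$ and $g_1$ grow at most like a fixed power of $1/\rho$. So \eqref{rep} applies to both, with a fixed large $J>2k$. Differentiating \eqref{rep}, we see that $\rho^{k+1}|g_1|$ is dominated by the image of $\rho^k|g|$ under \eqref{schur}. Conversely,
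$$
g(z)-g(0)=\int_0^1x^{c-1}\big(g_1(xz)-g_1(0)\big)\,dx,
$$
and $\int_0^1x^{c-1}|e_w^J(xz)-e_w^J(0)|\,dx\lesssim\rho(w)\omega(z,w)^{J-1}$. Hence $\rho^k|g-g(0)|$ is dominated by the image of $\rho^{k+1}|g_1|$. Finally, $\rho^k\in L^r_Z$.
\end{proof}

From now on $p,q,U,V,\kappa,X,Y$ are as in Theorem \ref{main}. Fix integers
$$
m>\kappa+n,\qquad K\ge2m\max\{p,q\},\qquad L\ge2K\max\{p,q\},\qquad M=2L .
$$
Everything stated below for $(p,U,X)$ holds equally for $(q,V,Y)$. Lemma \ref{LP} gives
\begin{equation}\label{high}
\|\rho^kR^jf\|_{p,U}\lesssim\|f\|_X,\qquad k\ge m,\quad 0\le j\le k .
\end{equation}
Put $\phi_w=e_w^M$ and
$$
SF=\int F(w)\phi_w\,d\tau(w),\qquad
W_pF(z)=\Big(\int|F(w)|^p\omega(z,w)^K\,d\tau(w)\Big)^{1/p}.
$$
For $\theta>0$, H\"older's inequality and \eqref{FR} give
\begin{equation}\label{H}
\begin{split}
\Big(\int|F(w)|\frac{\omega(z,w)^K}{\delta(z,w)^\theta}\,d\tau(w)\Big)^p
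&\lesssim\rho(z)^{-\theta(p-1)}\int|F(w)|^p\frac{\omega(z,w)^K}{\delta(z,w)^\theta}\,d\tau(w)\\
&\lesssim\rho(z)^{-\theta p}\,W_pF(z)^p .
\end{split}
\end{equation}

A function $\psi$ analytic near $\overline\B$ is a \emph{$J$-molecule at $w$} if
$$
|R^k\psi(z)|\le\rho(w)^{-k}\omega(z,w)^J,\qquad z\in\B,\quad 0\le k\le m .
$$
By \eqref{der}, $e_w^{J'}$ is a bounded multiple of a $J$-molecule at $w$ whenever $J'\ge J$.

\begin{lemma}\label{mol}
If $\psi_w$ is a measurable family of $K$-molecules at $w$, then
$$
\Big\|\int F(w)\psi_w\,d\tau(w)\Big\|_X\lesssim\|F\|_{p,U}.
$$
In particular $S:L^p_U\to X$ is bounded. Every $f\in X$ equals $SF$ for a continuous $F$ with $\|F\|_{p,U}\lesssim\|f\|_X$.
\end{lemma}

\begin{proof}
The integral converges locally uniformly because $\rho^K/U\in L^{p'}(\tau)$. Since $K\ge2m$, we have $\rho(z)^m|(I+R)^m\psi_w(z)|\lesssim(\rho(z)\rho(w)/\delta(z,w)^2)^m$, so \eqref{schur} gives the estimate.

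Let $Q=(R+M)\cdots(R+M+m-1)$. Then $Q\phi_w$ is a constant multiple of $\rho(w)^{-m}e_w^{M+m}$. By \eqref{rep}, $F=c\rho^mQf$ satisfies $QSF=Qf$ for a suitable constant $c$. As $Q$ is injective, $SF=f$. Now apply \eqref{high}.
\end{proof}

If $F$ has compact support, then $SF$ is analytic near $\overline\B$. Hence the polynomials are dense in $X$. Also, $X$ is reflexive, being isomorphic to a closed subspace of $L^p_U$.

Next we divide $\B$ into cells $T_\alpha$ indexed by a tree. The root has cell $\{|z|<1/2\}$, center $0$ and size $1$. For each $j\ge1$ choose a maximal set $\{\zeta_{j,i}\}_i\subset\partial\B$ whose mutual $\delta$-distances are at least $2^{-j}$. Partition $\partial\B$ into Borel sets $I_{j,i}$ by assigning each point to a $\delta$-nearest $\zeta_{j,i}$. The node $\alpha=(j,i)$ has size $\ell_\alpha=2^{-j}$, center $w_\alpha=(1-2^{-j})\zeta_{j,i}$ and cell
$$
T_\alpha=\{x\zeta:\ 1-2^{-j}\le x<1-2^{-j-1},\ \zeta\in I_{j,i}\}.
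$$
Its parent is the root if $j=1$, and otherwise the node $(j-1,i')$ with $\zeta_{j,i}\in I_{j-1,i'}$. For $z\in T_\alpha$, let $\pi(z)$ consist of $\alpha$ and its ancestors.

A $\delta$-ball of radius $\ell\le1$ in $\partial\B$ has measure $\approx\ell^n$ \cite[Proposition 5.1.4]{Ru}. Together with the triangle inequality for $\delta^{1/2}$, this gives
\begin{equation}\label{tree}
\tau(T_\alpha)\approx1,\qquad\text{and}\qquad
\delta(z,w_\alpha)\approx\rho(w_\alpha)\approx\ell_\alpha\quad\text{for }\alpha\in\pi(z).
\end{equation}
It also shows that, for fixed $C$ and any $w$, boundedly many nodes of each size satisfy $\delta(w,w_\alpha)\le C\ell_\alpha$. For $v,w$ in one cell we have $\omega(v,w)\approx1$, $U(v)\approx U(w)$ and $\omega(\cdot,v)\approx\omega(\cdot,w)$. Thus molecules at $v$ and at $w$ agree up to constant factors. By Lemma \ref{mol}, finite sums of $K$-molecules $\psi_\alpha$ at $w_\alpha$ satisfy
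\begin{equation}\label{disc}
\Big\|\sum_\alpha c_\alpha\psi_\alpha\Big\|_X\lesssim\|c\|_{p,U}:=\Big(\sum_\alpha|c_\alpha|^pU(w_\alpha)^p\Big)^{1/p}.
\end{equation}
For a nonnegative sequence $c$, write $c^*(z)=\max_{\alpha\in\pi(z)}c_\alpha$.

\begin{lemma}\label{max}
For every $F\in L^p_U$ there is a nonnegative sequence $c$ with $W_pF\lesssim c^*$ and $\|c\|_{p,U}\lesssim\|F\|_{p,U}$.
\end{lemma}

\begin{proof}
Given $z$ and $w$, some $\alpha\in\pi(z)$ has $\ell_\alpha\approx\delta(z,w)$. Then $\delta(w,w_\alpha)\le C_0\ell_\alpha$ by \eqref{tree}, for a fixed $C_0$. Hence
$$
W_pF(z)^p\lesssim\sum_{\alpha\in\pi(z)}b_\alpha,\qquad
b_\alpha=\ell_\alpha^{-K}\int_{\{\delta(\cdot,w_\alpha)\le C_0\ell_\alpha\}}|F|^p\rho^K\,d\tau .
$$
In the last integral $\rho(w)\lesssim\ell_\alpha$ and $U(w_\alpha)\lesssim U(w)(\ell_\alpha/\rho(w))^\kappa$. Since $K>\kappa p$, summing a geometric series gives $\sum_\alpha b_\alpha U(w_\alpha)^p\lesssim\|F\|^p_{p,U}$.

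Let $B_\alpha=\sum_{\gamma\in\pi(w_\alpha)}b_\gamma$. For $1\le\eta<2$, let $c_\alpha(\eta)^p$ be the sum of those numbers $2^k\eta$, $k\in\mathbb Z$, that lie in $(B_\alpha-b_\alpha,B_\alpha]$. Then $\int_1^2c_\alpha(\eta)^p\,d\eta/\eta=b_\alpha$, so $\|c(\eta)\|_{p,U}\lesssim\|F\|_{p,U}$ for some $\eta$. Take $c=c(\eta)$. If $z\in T_\alpha$ and $B_\alpha>0$, some $2^k\eta$ lies in $(B_\alpha/2,B_\alpha]$. It belongs to $(B_\gamma-b_\gamma,B_\gamma]$ for some $\gamma\in\pi(z)$. Thus $c^*(z)^p\ge B_\alpha/2$.
\end{proof}

\begin{lemma}\label{car}
Let $1<r<\infty$ and let $\mu$ be an $r$-Carleson measure for $X$. Then, for $c\ge0$, $F\in L^p_U$, $f\in X$ and each integer $i\ge0$,
\begin{gather*}
\|c^*\|_{L^r(\mu)}\lesssim\|\mu\|_{X,r}\|c\|_{p,U},\qquad
\|W_pF\|_{L^r(\mu)}\lesssim\|\mu\|_{X,r}\|F\|_{p,U},\\
\|\rho^iR^if\|_{L^r(\mu)}\lesssim\|\mu\|_{X,r}\|f\|_X .
\end{gather*}
\end{lemma}

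\begin{proof}
We may assume that $c$ has finite support. Let $f_\varepsilon=\sum\varepsilon_\alpha c_\alpha e_{w_\alpha}^K$, with independent uniformly distributed signs $\varepsilon_\alpha$. For $\alpha\in\pi(z)$, \eqref{tree} gives $c_\alpha\approx|\E[\varepsilon_\alpha f_\varepsilon(z)]|\le\E|f_\varepsilon(z)|$. Minkowski's inequality and \eqref{disc} yield the first estimate, and Lemma \ref{max} yields the second. For the third, the case $i=0$ is trivial. If $i\ge1$, write $f=SF$ as in Lemma \ref{mol}. Then $\rho^i|R^if|\lesssim W_pF$ by \eqref{der} and \eqref{H}.
\end{proof}

The last lemma of this section lets us change the order of the derivative in a Carleson condition. Many cases of it are well known.

\begin{lemma}\label{order}
Let $1<r<\infty$, let $Z$ be moderate and let $1/a=(1/r-1/p)_+$. For $g\in H(\B)$ and $N\in\mathbb Z$ put
$[g]_N=\sup\{\|\rho^Nfg\|_{r,Z}:\|f\|_X\le1\}$. Then
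\begin{equation}\label{diag}
\|\rho^Ng\|_{a,Z/U}\lesssim[g]_N .
\end{equation}
If $N$ is admissible for both $(r,Z)$ and $(a,Z/U)$, then for each $c\ge0$,
$$
[g]_N\approx|g(0)|+[(R+c)g]_{N+1}.
$$
\end{lemma}

\begin{proof}
Let $d\mu=|\rho^NgZ|^rd\tau$. By the first estimate of Lemma \ref{car}, the sequence $\mu(T_\alpha)^{1/r}/U(w_\alpha)$ multiplies $\ell^p$ into $\ell^r$ with norm $\lesssim[g]_N$. So its $\ell^a$ norm is $\lesssim[g]_N$. The sub-mean value property on Bergman balls of radius $1$, each of which meets boundedly many cells, now gives \eqref{diag}.

Let $g_1=(R+c)g$ and $\|f\|_X\le1$. Put
$$
A_i=\|\rho^{N+i}gR^if\|_{r,Z},\qquad A_i'=\|\rho^{N+1+i}g_1R^if\|_{r,Z}.
$$
Lemma \ref{car} gives $A_i\lesssim[g]_N$ and $A_i'\lesssim[g_1]_{N+1}$. Since $(R+c)(gR^if)=g_1R^if+gR^{i+1}f$, \eqref{lp} yields
$$
|g(0)f(0)|+A_0'\lesssim A_0+A_1,\qquad A_i\lesssim|g(0)|+A_i'+A_{i+1}.
$$
The first inequality shows that $|g(0)|+[g_1]_{N+1}\lesssim[g]_N$. Iterating the second gives $A_0\lesssim|g(0)|+[g_1]_{N+1}+A_m$. By H\"older's inequality, \eqref{sub}, \eqref{high} and \eqref{lp},
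$$
A_m\le\|\rho^Ng\|_{a,Z/U}\|\rho^mR^mf\|_{\max\{p,r\},U}
\lesssim|g(0)|+\|\rho^{N+1}g_1\|_{a,Z/U}.
$$
Applying \eqref{diag} to $g_1$ finishes the proof.
\end{proof}

\section{Truncation of analytic functions}

In this section we find an analytic substitute for $\min\{\re f,\xi\}$. If $f=SF$, we obtain it by multiplying $F$ by a cutoff, which is built from a Marcinkiewicz type integral of the level set.

\begin{lemma}\label{trunc}
Let $F$ be bounded and measurable with compact support in $\B$. Put $f=SF$ and $E_\xi=\{z\in\B:\re f(z)>\xi\}$ for $\xi>0$. There are continuous functions $\chi_\xi:\B\to[0,1]$, nondecreasing in $\xi$, with the following properties.
\begin{enumerate}
\item[(i)] If $\chi_\xi(z)>0$, then $\int_{E_\xi}\omega(z,v)^L\,d\tau(v)\lesssim1$.
\item[(ii)] If $z\in E_\xi$, then $|\re S(\chi_\xi F)(z)-\xi|\lesssim W_pF(z)$.
\end{enumerate}
The constants do not depend on $F$, $\xi$ or $z$.
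\end{lemma}

\begin{proof}
Let $A=32^L$. By \eqref{tree}, we can fix $c_0$ so that $c_0\int_{T_\alpha}\omega(y,v)^Ld\tau(v)>A$ for all $\alpha$ and all $y\in T_\alpha$. Write $E=E_\xi$ and define
$$
P(y)=c_0\int_E\omega(y,v)^L\,d\tau(v),\qquad\chi=\chi_\xi=(1-P)_+ .
$$
Since $L>n$, the function $P$ is finite and smooth in $\B$. Monotonicity in $\xi$ and (i) are clear.

To prove (ii), fix $z\in E$ and write $u=\re f$, $g=S(\chi F)$ and $W=W_pF(z)$. By \eqref{om}, $W_pF(xz)\lesssim W$ for $0\le x\le1$. Let $x_0$ be the least $x\in[0,1]$ with $P(xz)\ge A$, and let $x_0=1$ if there is no such $x$. Put $y_0=x_0z$. Then $P(xz)<A$ for $x<x_0$, and $P(y_0)\le A$ unless $x_0=0$. So \eqref{ray} gives
\begin{equation}\label{var}
\int_0^{x_0}\rho(xz)^{\theta-1}\int_E\frac{\omega(xz,v)^L}{\delta(xz,v)^\theta}\,d\tau(v)\,dx\lesssim1,\qquad\theta\in\{1/2,1\}.
\end{equation}

\emph{Step 1: the oscillation of $f$.} Let $\vartheta=1/(2p)$ and
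$$
I(y)=\int|F(w)|\frac{\omega(y,w)^K}{\delta(y,w)^{\vartheta}}\,d\tau(w).
$$
By \eqref{hol} and $M\ge K$, for all $y,v\in\B$,
\begin{equation}\label{osc}
|f(v)-f(y)|\lesssim\delta(y,v)^{\vartheta}\,\omega(y,v)^{-K}I(y).
\end{equation}
We draw three consequences. First, if $P(xz)\le A$, the cell containing $xz$ contains a point $v\notin E$, by the choice of $c_0$. For this $v$, \eqref{osc} and \eqref{H} give $|f(v)-f(xz)|\lesssim W$. Hence
\begin{equation}\label{upper}
u(xz)\le\xi+CW\qquad\text{whenever }P(xz)\le A .
\end{equation}
Second, $|f(0)|+|g(0)|\lesssim I(0)\lesssim W$. Thus $|f(v)|\lesssim\rho(v)^{-K}W$ by \eqref{osc}, and $\xi P(0)\le c_0\int|f|\rho^Ld\tau\lesssim W$. Hence
\begin{equation}\label{origin}
|f(0)|+|g(0)|+\xi(1-\chi(0))\lesssim W .
\end{equation}
Third, since $L-Kp>n$, \eqref{osc}, \eqref{FR} and \eqref{H} give
\begin{align*}
\int|f(v)-f(y)|^p\frac{\omega(y,v)^L}{\delta(y,v)}\,d\tau(v)
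&\lesssim\rho(y)^{-1/2}I(y)^p\\
&\lesssim\rho(y)^{\vartheta-1}\int|F(w)|^p\frac{\omega(y,w)^K}{\delta(y,w)^\vartheta}\,d\tau(w).
\end{align*}
Putting $y=xz$ and using \eqref{ray}, we get
\begin{equation}\label{energy}
\int_0^1\int|f(v)-f(xz)|^p\frac{\omega(xz,v)^L}{\delta(xz,v)}\,d\tau(v)\,dx\lesssim W^p .
\end{equation}

\emph{Step 2: the oscillation of $\chi$.} On $[0,1]\times\B$ let
$$
d\nu(x,w)=\frac{\omega(xz,w)^M}{\delta(xz,w)}\,d\tau(w)\,dx .
$$
We claim that
\begin{equation}\label{bv}
\iint|\chi(w)-\chi(xz)|\,d\nu(x,w)\lesssim1 .
\end{equation}
By \eqref{hol},
$$
|\chi(w)-\chi(y)|\le|P(w)-P(y)|\lesssim
\frac{\delta(y,w)^{1/2}}{\omega(y,w)^L}\int_E\frac{\omega(y,v)^L}{\delta(y,v)^{1/2}}\,d\tau(v).
$$
Put $y=xz$ and integrate in $w$, using \eqref{FR} with $J=M-L$ and $\theta=1/2$. This bounds the part of \eqref{bv} where $x<x_0$ by the integral \eqref{var} with $\theta=1/2$.

It remains to treat $x_0\le x\le1$ when $x_0<1$. Then $P(y_0)\ge A$, and \eqref{om} gives
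$$
P(w)\ge\big(\omega(w,y_0)/8\big)^LP(y_0)\ge\big(4\omega(w,y_0)\big)^L .
$$
So $\chi(w)>0$ forces $\delta(w,y_0)>4\rho(y_0)$. On the other hand, $\delta(xz,y_0)\le\rho(y_0)$. Therefore $\chi(xz)=0$, and $\chi(w)>0$ implies
$$
\delta(xz,w)\ge\tfrac12\delta(y_0,w)-\rho(y_0)\ge\tfrac14\delta(y_0,w).
$$
By \eqref{FR}, the remaining part of \eqref{bv} is at most a constant times
$$
(1-x_0)\int\frac{\omega(y_0,w)^M}{\delta(y_0,w)}\,d\tau(w)\lesssim\frac{1-x_0}{\rho(y_0)}\le1 .
$$

\emph{Step 3: integration along the radius.} We have
$$
\frac d{dx}g(xz)-\chi(xz)\frac d{dx}f(xz)
=\int F(w)\big(\chi(w)-\chi(xz)\big)\frac d{dx}\phi_w(xz)\,d\tau(w),
$$
and $|\frac d{dx}\phi_w(xz)|\le M\omega(xz,w)^M/\delta(xz,w)$. By \eqref{ray}, $\iint|F|^pd\nu\lesssim W^p$. Since $|\chi(w)-\chi(xz)|\le1$, H\"older's inequality, \eqref{bv} and \eqref{origin} give
$$
\re g(z)=\int_0^1\chi(xz)\frac d{dx}u(xz)\,dx+O(W).
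$$
The function $x\mapsto\chi(xz)$ is Lipschitz, and it vanishes on $(x_0,1]$. Integrating by parts, the last integral equals
\begin{equation}\label{parts}
\chi(z)\big(u(z)-\xi\big)+\chi(0)\big(\xi-u(0)\big)
-\int_0^{x_0}\big(u(xz)-\xi\big)\frac d{dx}\chi(xz)\,dx .
\end{equation}
The first term is $O(W)$ by \eqref{upper}, because $u(z)>\xi$. The second is $\xi+O(W)$ by \eqref{origin}. For the third, note that
$$
\Big|\frac d{dx}\chi(xz)\Big|\lesssim\int_E\frac{\omega(xz,v)^L}{\delta(xz,v)}\,d\tau(v)
$$
for almost every $x$. If $v\in E$ and $x<x_0$, then $u(v)>\xi$ and \eqref{upper} give
$$
-|f(v)-f(xz)|\le u(xz)-\xi\le CW .
$$
So the third term of \eqref{parts} is at most a constant times
$$
\int_0^{x_0}\int_E\big(W+|f(v)-f(xz)|\big)\frac{\omega(xz,v)^L}{\delta(xz,v)}\,d\tau(v)\,dx .
$$
This is $O(W)$ by H\"older's inequality, \eqref{var} with $\theta=1$, and \eqref{energy}. Thus $\re g(z)=\xi+O(W)$.
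\end{proof}

\section{Bounded Hankel forms and Hankel type operators}

In this section we prove the results stated in the introduction. For the next two lemmas, suppose that $\Gamma_h$ is bounded on $X\times Y$.

The functional $\Lambda(\psi)=\langle\psi,h\rangle$ is defined for all $\psi$ analytic near $\overline\B$. It is continuous under uniform convergence on any fixed neighborhood of $\overline\B$. Hence $|\Lambda(fg)|\le\|\Gamma_h\|\|f\|_X\|g\|_Y$ for all $f,g$ analytic near $\overline\B$. Put $\beta(w)=\Lambda(\phi_w)$, and for $w\in T_\alpha$ put
$$
\beta^\#(w)=\sup\{|\Lambda(\psi)|:\ \psi\text{ is a $2K$-molecule at }w_\alpha\}.
$$
This is finite by \eqref{disc}. Every $2K$-molecule $\psi$ at $w$ satisfies $|\Lambda(\psi)|\lesssim\beta^\#(w)$. In particular $|\beta|\lesssim\beta^\#$. Below, $F$ and $G$ are bounded measurable functions with compact support in $\B$.

\begin{lemma}\label{simple}
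We have
$$
\int\big(|G|\,W_pF+|F|\,W_qG\big)\beta^\#\,d\tau\lesssim\|\Gamma_h\|\|F\|_{p,U}\|G\|_{q,V}.
$$
\end{lemma}

\begin{proof}
By symmetry it is enough to treat the first term. Take $c$ from Lemma \ref{max}, and let $d_\alpha=\int_{T_\alpha}|G|\,d\tau$. The set $\mathcal A=\{\alpha:d_\alpha\ne0\}$ is finite, and $\|d\|_{q,V}\lesssim\|G\|_{q,V}$. For $\alpha\in\mathcal A$ choose $\alpha^*\in\pi(w_\alpha)$ with $c_{\alpha^*}=c^*(w_\alpha)$. Choose also a $2K$-molecule $\psi_\alpha$ at $w_\alpha$ with $\Lambda(\psi_\alpha)\ge\beta^\#(w_\alpha)/2$.

By \eqref{tree} and \eqref{om}, $\omega(z,w_\alpha)\lesssim\omega(z,w_{\alpha^*})$. Also $\rho(w_\alpha)\le\rho(w_{\alpha^*})$. So \eqref{der} gives
$$
|R^ke_{w_{\alpha^*}}^{-K}(z)|\lesssim\rho(w_\alpha)^{-k}\omega(z,w_\alpha)^{-K}.
$$
By the Leibniz rule, $\psi_\alpha e_{w_{\alpha^*}}^{-K}$ is a bounded multiple of a $K$-molecule at $w_\alpha$. Let $\mathcal A^*=\{\alpha^*:\alpha\in\mathcal A\}$. With independent random signs, put
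$$
f_\varepsilon=\sum_{\gamma\in\mathcal A^*}\varepsilon_\gamma c_\gamma e_{w_\gamma}^K,\qquad
g_\varepsilon=\sum_{\alpha\in\mathcal A}\varepsilon_{\alpha^*}d_\alpha\psi_\alpha e_{w_{\alpha^*}}^{-K}.
$$
By \eqref{disc}, $\|f_\varepsilon\|_X\lesssim\|F\|_{p,U}$ and $\|g_\varepsilon\|_Y\lesssim\|G\|_{q,V}$. The lemma now follows from
\[
\int|G|\,W_pF\,\beta^\#d\tau\lesssim\sum_{\alpha\in\mathcal A}c_{\alpha^*}d_\alpha\Lambda(\psi_\alpha)=\E\,\Lambda(f_\varepsilon g_\varepsilon).\qedhere
\]
\end{proof}

\begin{lemma}\label{para}
The bilinear form $\Pi(F,G)=\int(G\,SF+F\,SG)\,\beta\,d\tau$ satisfies
$$
|\Pi(F,G)|\lesssim\|\Gamma_h\|\|F\|_{p,U}\|G\|_{q,V}.
$$
\end{lemma}

\begin{proof}
Let $\psi_{w,z}=(\phi_w-\phi_w(z))\phi_z-\phi_z(w)\phi_w$. This is symmetric in $w$ and $z$, and
\begin{equation}\label{rem}
\Lambda(SF\cdot SG)-\Pi(F,G)=\iint F(w)G(z)\Lambda(\psi_{w,z})\,d\tau(w)\,d\tau(z).
\end{equation}
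By Lemma \ref{mol}, it suffices to estimate the right side. By symmetry we need only consider the region $\rho(z)\le\rho(w)$. There we claim that $\psi_{w,z}$ is $O(\eta)$ times a $2K$-molecule at $z$, where
$$
\eta=\omega(z,w)^K\big(\rho(z)/\delta(z,w)\big)^{1/2}.
$$

Let $y\in\B$. Both $\delta(y,z)$ and $\delta(y,w)$ are at least $\rho(z)/2$, so the triangle inequality gives
$$
\frac1{\delta(y,w)}\le\frac8{\delta(z,w)\,\omega(y,z)} .
$$
Using this with \eqref{hol}, we get
$$
|\phi_w(y)-\phi_w(z)|\lesssim\Big(\frac{\delta(y,z)}{\delta(z,w)}\Big)^{1/2}\Big(\frac{\omega(z,w)}{\omega(y,z)}\Big)^K=\eta\,\omega(y,z)^{-K-1/2}.
$$
Using it with \eqref{der}, we get for $1\le k\le m$
$$
\rho(z)^k|R^k\phi_w(y)|\lesssim\omega(y,w)^K\Big(\frac{\rho(z)}{\delta(y,w)}\Big)^{1/2}\lesssim\eta\,\omega(y,z)^{-K-1/2}.
$$
As $M\ge3K+1$, the Leibniz rule proves the claim for $(\phi_w-\phi_w(z))\phi_z$. For the other term and $0\le k\le m$, \eqref{der} and \eqref{om} give
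$$
\rho(z)^k|\phi_z(w)R^k\phi_w(y)|\lesssim\omega(w,z)^M\omega(y,w)^{2K}\lesssim\omega(w,z)^{K+1/2}\omega(y,z)^{2K}.
$$
Since $\omega(w,z)\le\omega(z,w)$, we have $\omega(w,z)^{K+1/2}\le\eta$. This proves the claim.

Thus $|\Lambda(\psi_{w,z})|\lesssim\eta\,\beta^\#(z)$. By \eqref{H} with $\theta=1/2$, this region contributes at most a constant times $\int|G|\,W_pF\,\beta^\#d\tau$ to \eqref{rem}. Now apply Lemma \ref{simple}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Necessity.} Suppose that $\Gamma_h$ is bounded. Let $F,G$ be bounded with compact support, with $\|F\|_{p,U}\le1$ and $\|G\|_{q,V}\le1$. Put $f=SF$. We first show that
\begin{equation}\label{goal}
\int|fG\beta|\,d\tau\lesssim\|\Gamma_h\| .
\end{equation}
Changing the argument of $G$, we may assume that $G\beta\ge0$. Considering $\pm F$ and $\pm iF$, it is enough to estimate $\int(\re f)_+G\beta\,d\tau$. With the notation of Lemma \ref{trunc}, put
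$$
F_k=(\chi_{2^k}-\chi_{2^{k-1}})F,\qquad
G_k=G\,\mathbf 1_{E_{2^k}\setminus E_{2^{k+1}}},\qquad k\in\mathbb Z .
$$
Then $\sum|F_k|\le|F|$, by the monotonicity of $\chi_\xi$, and $\sum|G_k|\le|G|$. By Lemma \ref{trunc}(ii), $\re SF_k=2^{k-1}+O(W_pF)$ on $E_{2^k}$. Hence $\re f\le4\re SF_k+CW_pF$ wherever $G_k\ne0$. Summing over any finite set of indices $k$, we obtain
\begin{equation}\label{three}
\begin{split}
\sum_k\int(\re f)G_k\beta\,d\tau\lesssim{}&\Big|\sum_k\Pi(F_k,G_k)\Big|+\sum_k\int|F_k\,SG_k\,\beta|\,d\tau\\
&+\int|G\beta|\,W_pF\,d\tau .
\end{split}
\end{equation}
The last term is $O(\|\Gamma_h\|)$ by Lemma \ref{simple}. So is the first, by Lemma \ref{para} and the identity
$$
\sum_k\Pi(F_k,G_k)=\E\,\Pi\Big(\sum_k\varepsilon_kF_k,\sum_k\varepsilon_kG_k\Big).
$$
If $F_k(z)\ne0$, then $\chi_{2^k}(z)>0$. In that case H\"older's inequality and Lemma \ref{trunc}(i) give
$$
|SG_k(z)|\lesssim W_qG(z)\Big(\int_{E_{2^k}}\omega(z,v)^L\,d\tau(v)\Big)^{1/q'}\lesssim W_qG(z).
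$$
So the middle term of \eqref{three} is $\lesssim\int|F\beta|\,W_qG\,d\tau\lesssim\|\Gamma_h\|$, again by Lemma \ref{simple}. Monotone convergence now proves \eqref{goal}.

Taking the supremum over $G$ gives $\|\beta\,SF\|_{q',1/V}\lesssim\|\Gamma_h\|\|F\|_{p,U}$. By Lemma \ref{mol} and Fatou's lemma,
\begin{equation}\label{betaC}
\|f\beta\|_{q',1/V}\lesssim\|\Gamma_h\|\|f\|_X,\qquad f\in X .
\end{equation}
The Cauchy formula shows that $\overline\beta$ is a constant multiple of $\rho^MQh$, where now $Q=(R+n)\cdots(R+M-1)$. Use the notation of Lemma \ref{order} with $r=q'$ and $Z=\rho^n/V$. Then \eqref{betaC} says that $[Qh]_{M-n}\lesssim\|\Gamma_h\|$, while $\|\mu_1\|_{X,q'}=[R^Nh]_N$.

The weights $Z$ and $Z/U$ are moderate with exponent $2\kappa+n$. So every integer greater than $2\kappa+2n$, including $M-n$, is admissible for both pairs in Lemma \ref{order}. For the power weights,
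$$
Z=\rho^{n/q'+t},\qquad Z/U=\rho^{n/a+s+t-n(1/p+1/q-1)_+},
$$
so every integer satisfying \eqref{thr} is admissible. Repeated use of Lemma \ref{order} gives
$$
|h(0)|+[R^Nh]_N\approx|h(0)|+[R^NQh]_{N+M-n}\approx[Qh]_{M-n}\lesssim\|\Gamma_h\| .
$$
Exchanging $X$ and $Y$ gives the estimate for $\mu_2$.

\emph{Sufficiency.} Let $f,g$ be polynomials. Integration in polar coordinates and the orthogonality of homogeneous polynomials give
\begin{equation}\label{LPid}
\Gamma_h(f,g)=f(0)g(0)\overline{h(0)}+c\int R^{2m}(fg)\,\overline{R^Nh}\,\Big(\log\frac1{|z|}\Big)^{N+2m-1}\frac{dA}{|z|^{2n}},
\end{equation}
where $c=c(n,N,m)$ and the integral is the limit of those over $\{|z|<x\}$ as $x\to1^-$.

Both $R^{2m}(fg)$ and $R^Nh$ vanish at $0$, and $|R^Nh|\lesssim\|\mu_1\|_{X,q'}$ on $\{|z|\le3/4\}$. By Cauchy's estimates, the integral over $\{|z|\le1/2\}$ is $O(\|\mu_1\|_{X,q'}\|f\|_X\|g\|_Y)$. For $x\ge1/2$, the integral over $\{|z|>x\}$ is at most a constant times
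$$
\sum_{i+j=2m}\int_{\{|z|>x\}}|\rho^iR^if|\,|\rho^jR^jg|\,\rho^{n+N}|R^Nh|\,d\tau .
$$
Let $\mu_1^x,\mu_2^x$ be the restrictions of $\mu_1,\mu_2$ to $\{|z|>x\}$. A term with $j\ge m$ is at most $\|\rho^iR^if\|_{L^{q'}(\mu_1^x)}\|\rho^jR^jg\|_{q,V}$, and the terms with $i\ge m$ are symmetric. By Lemma \ref{car} and \eqref{high}, the sum is at most a constant, independent of $x$, times
\begin{equation}\label{tail}
\big(\|\mu_1^x\|_{X,q'}+\|\mu_2^x\|_{Y,p'}\big)\|f\|_X\|g\|_Y .
\end{equation}
Taking $x=1/2$ completes the proof of \eqref{norm}.
\end{proof}

One of the two conditions is often redundant.

\begin{prop}\label{one}
In Theorem \ref{main}, let $U=\rho^{n/p-s}$ and $V=\rho^{n/q-t}$. If $t<0$, or if $p=q$ and $s\ge t$, then $\|\mu_2\|_{Y,p'}\lesssim\|\mu_1\|_{X,q'}$.
\end{prop}

\begin{proof}
Let $g\in Y$ and $1/a=(1-1/p-1/q)_+$. If $t<0$, then $\|g\|_Y\approx\|g\|_{q,V}$. By H\"older's inequality, \eqref{sub} and \eqref{diag},
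$$
\|g\|_{L^{p'}(\mu_2)}\le\|g\|_{\max\{q,p'\},V}\,\|\rho^NR^Nh\|_{a,\rho^n/(UV)}\lesssim\|g\|_Y\|\mu_1\|_{X,q'} .
$$
If $p=q$, then $d\mu_2=\rho^{(s-t)p'}d\mu_1$, so we may assume that $s>t$. Write $g=SG$ as in Lemma \ref{mol} and put $F=\rho^{s-t}G$. Then $\|F\|_{p,U}=\|G\|_{q,V}$. Since $s-t\le2\kappa\le M-K$, \eqref{H} with $\theta=s-t$ gives $\rho^{s-t}|g|\lesssim W_pF$. Now apply Lemma \ref{car}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{disk}]
If $\Hl$ is bounded, then $\Hl(1)$ is analytic, and hence so is $h$. So assume that $h\in H(\D)$. For polynomials $f=\sum a_kz^k$ and $g=\sum b_jz^j$ we have $\Gamma_h(f,g)=\sum_{j,k}\lambda_{j+k}a_kb_j$. The dual of $B_{q'}^{-t}$ is $B_q^t$ under the pairing $\sum_ja_jb_j$; see for example \cite[Section 2]{CF}. Thus $\Hl:B_p^s\to B_q^t$ is the operator associated with the form $\Gamma_h$ on $B_p^s\times B_{q'}^{-t}$. Apply Theorem \ref{main} to this pair of spaces, and Proposition \ref{one} to this pair in both orders.
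\end{proof}

\begin{proof}[Proof of Corollary \ref{DA}]
Comparing the norms of monomials gives $\langle\varphi,b\rangle_{H_n^2}=\langle\varphi,h\rangle$ for polynomials $\varphi$, where $h=(R+1)\cdots(R+n-1)b/(n-1)!$. Apply Theorem \ref{main} with $p=q=2$, $s=t=(n-1)/2$ and $N=k$. Here $\mu_1=\mu_2$, so (i) is equivalent to $[R^kh]_k<\infty$, where $[g]_j$ is the Carleson norm of $|g|^2\rho^{2j+n-2}dA$. Lemma \ref{order} applies to every integer $j>-(n-1)/2$, and so to every $j\ge k-n+1$. It gives $[R^kh]_k\approx[R^kb]_{k-n+1}$. The finiteness of the last quantity is (ii).
\end{proof}

\section{Compact Hankel forms and Hankel type operators}

In this section we prove the compact versions of Theorems \ref{disk} and \ref{main}. A bounded form on $X\times Y$ is called compact if the associated operator $X\to Y^*$ is compact.

\begin{theor}\label{compact}
In the setting of Theorem \ref{main}, $\Gamma_h$ is compact if and only if $\mu_1$ is a vanishing $q'$-Carleson measure for $X$ and $\mu_2$ is a vanishing $p'$-Carleson measure for $Y$. In particular, $\Hl:B_p^s\to B_q^t$ is compact if and only if $h\in H(\D)$ and both measures in Theorem \ref{disk} are vanishing Carleson measures.
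\end{theor}

\begin{proof}
Suppose that both measures are vanishing. Multiplication by $\mathbf 1_{\{|z|>x\}}$ tends to zero uniformly on compact subsets of $L^{q'}(\mu_1)$ and of $L^{p'}(\mu_2)$. So the two Carleson norms in \eqref{tail} tend to $0$ as $x\to1^-$. Thus $\Gamma_h$ is the norm limit of the forms obtained by restricting the integral in \eqref{LPid} to $\{|z|\le x\}$. These forms are compact by Montel's theorem.

Conversely, suppose that the operator $T:X\to Y^*$ associated with $\Gamma_h$ is compact. Let $C_xf(z)=f(xz)$. By \eqref{om}, $C_x\phi_w$ is a bounded multiple of a $K$-molecule at $w$. So by Lemma \ref{mol} the operators $C_x$, $0<x<1$, are uniformly bounded on $X$ and on $Y$. By reflexivity, the Taylor coefficient functionals span dense subspaces of $X^*$ and $Y^*$. Hence $C_x^*\to I$ strongly on both spaces, and the compactness of $T$ gives $\|C_x^*TC_x-T\|\to0$. The operator $C_x^*TC_x$ is associated with $\Gamma_{C_xh}$.

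Let $Z=\rho^n/V$. Applying \eqref{norm} to $h-C_xh$, we see that the operator $f\mapsto\rho^NfR^Nh$ from $X$ to $L^{q'}_Z$ is the norm limit of the operators $f\mapsto\rho^NfR^NC_xh$. Since $R^NC_xh$ is bounded, it remains to show that $f\mapsto\rho^Nf$ is compact from $X$ to $L^{q'}_Z$. The conditions on $N$ are strict inequalities, so $N$ stays admissible when $Z$ is replaced by $\rho^{-\epsilon}Z$ for a small $\epsilon>0$. Lemma \ref{order} with $g=1$ and $c=0$ then gives $\|\rho^{N-\epsilon}f\|_{q',Z}\lesssim\|f\|_X$. Together with Montel's theorem, this gives the required compactness. Thus $\mu_1$ is vanishing, and by symmetry so is $\mu_2$.
\end{proof}

\section{Final remarks}

We first show that both conditions in Theorem \ref{disk} are needed. Take $p=2$, $s=2$, $q=4$ and $t=-2$. The spaces $B_2^2$ and $B_{4/3}^2$ embed in $H^\infty$, so their Carleson measures are just the finite measures. Thus (i) says that $h\in B_4^{-2}$, and (ii) says that $h\in B_2^{-2}$. The lacunary series $\sum_{j\ge1}j^{-1/2}4^jz^{2^j}$ satisfies (i) but not (ii). The function $(1-z)^{-7/3}$ satisfies (ii) but not (i).

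In \cite{BGSW}, boundedness of $\Hl$ includes the convergence of $\sum_k\lambda_{j+k}a_k$ for every $f$ in the domain. This agrees with the definition used here. Indeed, by the M. Riesz theorem, Taylor series converge in the norm of $B_p^s$ when $n=1$ and $1<p<\infty$.

Finally, the argument is confined to finite exponents greater than $1$. In particular, the estimate \eqref{energy} uses $p<\infty$, and we make no claim about forms in which one factor is a Bloch type space.

\end{document}
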